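\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[a4paper,left=2.3cm,right=2.3cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{satz}{Proposition}[section]
\newtheorem{lem}[satz]{Lemma}
\newtheorem{thm}[satz]{Theorem}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[satz]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\numberwithin{equation}{section}

\title[Symmetry of steady water waves with arbitrary profile]{Symmetry of large steady water waves\\ with arbitrary profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the \emph{a priori} symmetry of irrotational gravity waves traveling on water of finite depth. Nothing is assumed about the shape of the wave: it need not be periodic, decaying, or monotone anywhere. We prove that if the relative speed $q$ on the free surface satisfies $q^3\geq gQ/5$, where $Q$ is the flux, then the flow is symmetric about every crest and every trough. It is therefore a uniform stream, a Stokes wave or a solitary wave. Such a classification was previously known only in perturbative regimes. According to published computations, the present range contains solitary waves of two thirds of the greatest height. Some restriction is necessary, since waves with unequal crests exist near the highest wave. In place of the method of moving planes we use a weighted Cauchy integral, which shows that a wave cannot be tangent to its mirror image without coinciding with it. The argument also applies to the nonlocal dispersive equation with symbol $\tanh(k)/k$.
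\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the symmetry of two-dimensional irrotational gravity waves traveling at constant speed over a flat bed. In a frame moving with the wave, the fluid occupies the domain $D=\{(x,y): x\in\R,\ 0<y<\eta(x)\}$, and its velocity $(u,v)$ satisfies
\begin{equation}\label{eq:Euler}
\begin{aligned}
u_x+v_y&=0,\qquad u_y-v_x=0 &&\mbox{in } D,\\
v&=0 &&\mbox{on } y=0,\\
v&=u\eta',\qquad \tfrac12(u^2+v^2)+g\eta=R\qquad &&\mbox{on } y=\eta(x).
\end{aligned}
\end{equation}
Here $g>0$ is the acceleration of gravity and $R$ is the Bernoulli constant. By a \emph{steady wave} we mean a solution with $\eta\in C^2(\R)$ positive, $(u,v)\in C^1(\overline D)$ bounded, and $\inf_D u>0$. The flux $Q=\int_0^{\eta(x)}u\,dy$ is then a positive constant. We show that, up to an explicit and large amplitude, the only steady waves are the classical symmetric ones.

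\medskip

Whether a steady wave has to be symmetric is an old question. Garabedian \cite{Gar} gave a positive answer for periodic waves whose streamlines rise and fall once per period. His proof was simplified by Toland \cite{Tol}. It suffices to require this monotonicity of the surface alone \cite{OS}, also in the presence of vorticity \cite{CE,CEW}. Several crests per period are admitted in \cite{Hur,MM}, provided that the flow has a monotone structure at a lowest trough. For nonlocal model equations
\begin{equation}\label{eq:model}
\mathsf u_t+(\mathsf u^2+L\mathsf u)_x=0,\qquad \widehat{L\mathsf u}(k)=m(k)\hat{\mathsf u}(k),
\end{equation}
Bruell and Pei \cite{BP} weakened monotonicity to a \emph{reflection criterion}, which asks that the profile lie strictly above its mirror image on some half period. For solitary waves, decay at infinity can be used instead \cite{CS,KLW}. These hypotheses all serve to start a comparison argument, usually the method of moving planes. One would like to know, and this is the question behind \cite{BP}, whether any information on the shape of the wave is needed.

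\medskip

The conclusion of these theorems does not hold for all waves. Periodic waves with unequal crests were computed in \cite{ChS,VB}. Their bifurcation from Stokes waves near the highest wave was proved by Buffoni, Dancer and Toland \cite{BDT} for infinite depth and by Kozlov \cite{Koz} for finite depth. Zufiria computed non-symmetric waves on deep water \cite{Z2} and in a weakly nonlinear model for finite depth \cite{Z1}. With vorticity, non-symmetric periodic waves were recently constructed by Wang, Yan and Zhou \cite{WYZ}. For the irrotational Euler equations, these phenomena have been found at large amplitude. This suggests a hypothesis on the size of the wave in place of one on its shape.

Such a hypothesis is also in line with the description of steady waves by Benjamin and Lighthill \cite{BL}. Their inequalities for the flow force are now known for all waves \cite{Lok}. To our knowledge, however, it has been shown only in perturbative regimes that every wave is a Stokes wave or a solitary wave. Center manifold theory gives this for sufficiently small solutions \cite{Kir,Mie}. Kozlov and Kuznetsov \cite{KK} proved it for Bernoulli constants sufficiently close to the critical one, under a bound on the slope, and their result was extended to rotational flows in \cite{KKL}.

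\medskip

Our hypothesis involves only the speed and the inclination at the free surface,
\[
q=\sqrt{u^2+v^2}=\sqrt{2(R-g\eta)},\qquad \theta=-\arctan\eta',\qquad \theta_*:=\sup|\theta|<\frac\pi2 .
\]
\begin{description}
\item[Slope criterion] A steady wave satisfies the \emph{slope criterion} if
\[
3|\sin\theta|+1-\cos\theta_*\leq \frac{2\pi q^3}{gQ}\qquad\mbox{at every point of the free surface}.
\]
\end{description}
The criterion is invariant under translations and reflections, and it places no restriction on the number, spacing or order of the crests. We call a flow \emph{symmetric about} $x=x_0$ if $\eta$ and $u$ are even and $v$ is odd with respect to $x_0$.

\begin{mainthm}[Symmetry of steady waves]
Let a steady wave satisfy one of the following conditions:
\begin{enumerate}[(1)]
\item $q^3\geq gQ/5$ on the free surface;
\item the slope criterion.
\end{enumerate}
Then the flow is symmetric about every critical point of $\eta$, and it is one of the following:
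\begin{enumerate}[(a)]
\item a uniform stream;
\item a Stokes wave: the flow is periodic, and $\eta$ has exactly two critical points per minimal period, one crest and one trough;
\item a solitary wave: $\eta$ has exactly one critical point, and tends to the same limit as $x\to\pm\infty$.
\end{enumerate}
\end{mainthm}

We prove in Proposition \ref{prop:height} that (1) implies (2), and in Theorem \ref{thm:class} that (2) implies the assertion. The waves in (c) are known to be waves of elevation \cite{KLW}. In particular, every non-symmetric wave, every wave with unequal crests, and every wave that is neither periodic nor solitary has a surface point at which $q^3<gQ/5$.

\medskip

Condition (1) is just the bound $g\eta\leq R-\frac12(gQ/5)^{2/3}$ on the height. To indicate its size, we recall that $gQ/q^3$ takes every value in $(1,\infty)$ at the crests of the solitary waves of Amick and Toland \cite{AT}. Consider the value $5$, and let $d$ be the depth at infinity, $a$ the amplitude and $\mathrm{Fr}>1$ the Froude number of this wave. Bernoulli's law gives
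\[
\frac ad=\frac{\mathrm{Fr}^2}{2}\Big(1-(5\,\mathrm{Fr}^2)^{-2/3}\Big)>0.32 .
\]
The computed relation between speed and amplitude \cite{LHF} yields $a/d\approx0.57$, to be compared with $a/d\approx 0.83$ for the highest wave \cite{HVB}. These numerical values play no role in the proofs. We do not claim that the constant $5$ is optimal, and we do not determine the amplitude at which symmetry first fails. The slope criterion becomes more restrictive as the ratio of depth to wavelength grows, and it says nothing about infinite depth.

\medskip

The proof does not move a plane. We place one plane at an arbitrary critical point, where the wave is tangent to its mirror image, and show that the two coincide. This is the \emph{tangency lemma} (Lemma \ref{lem:tangency}). It substitutes for the uniqueness theorem for initial value problems, which makes every solution of a reversible second-order ordinary differential equation even about its critical points. In the strip of the complex potential $\zeta$, the difference $F$ between the logarithmic velocities of the wave and of its mirror image is holomorphic. We integrate $F^2/\sinh^2(\pi\zeta)$ over half of the strip. Tangency cancels the pole at the surface, and Cauchy's theorem shows that a certain integral along the surface is negative unless $F=0$. Bernoulli's law and the slope criterion show that the same integral is nonnegative.

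Symmetry was deduced from the absence of tangencies by van den Berg \cite{vdB} for fourth-order ordinary differential equations. Our integral is an identity of Rellich type. It is related in spirit to the monotonicity formula with which Frank, Lenzmann and Silvestre \cite{FLS} showed that a radial solution of a linear fractional equation is determined by its value at the origin. The contribution here is the singular weight, which requires neither decay nor a monotone coefficient, and its use for the exact nonlinear difference of two water waves.

\medskip

Section \ref{S:2} rewrites \eqref{eq:Euler} in terms of the operator $L$ with symbol $\tanh(k)/k$ and proves the weighted identity. Section \ref{S:3} contains the a priori bounds, the tangency lemma and the classification. It ends with the corresponding result for \eqref{eq:model}.

\section{The nonlocal operator and a weighted identity}\label{S:2}

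We measure lengths in units of $(Q^2/g)^{1/3}$ and velocities in units of $(gQ)^{1/3}$. Thus $g=Q=1$ from now on, and $R$ denotes the scaled Bernoulli constant.

\subsection{Hodograph variables}
Let
\[
S:=\{\zeta=s+it: s\in\R,\ -1<t<0\}.
\]
We denote by $\A$ the set of bounded holomorphic functions on $S$ that are continuously differentiable up to the boundary and real on the line $t=-1$. If a function on $\overline S$ is written with one real argument, its trace on $t=0$ is meant, and a prime denotes the derivative of this trace. The class $\A$ is invariant under horizontal translations and under the reflection
\[
\tilde f(\zeta):=\overline{f(-\bar\zeta)}.
\]

Given a steady wave, let $\varphi$ be its velocity potential and $\psi$ its stream function, with $\psi=0$ on the bed and $\psi=1$ on the surface. Then $\zeta=\varphi+i(\psi-1)$ is a holomorphic function of $z=x+iy$, with derivative $u-iv$. Since $\psi_y=u>0$, every level set of $\psi$ is a graph over $\R$. Along this graph we have $d\varphi/dx=u+v^2/u\geq\inf u>0$. Hence $z\mapsto\zeta$ is a $C^2$-diffeomorphism of $\overline D$ onto $\overline S$. We regard
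\[
\omega=\tau+i\theta:=\log(u-iv),\qquad |\theta|<\frac\pi2,
\]
as a function of $\zeta$. Then $\omega\in\A$ and $dz/d\zeta=e^{-\omega}$. On $t=0$ we have $e^\tau=q$, and $\theta$ is the angle defined in the introduction. Differentiating $\frac12q^2+y=R$ along $t=0$ and using $y_s=-q^{-1}\sin\theta$, we obtain
\begin{equation}\label{eq:Bern}
p'=3\sin\theta,\qquad\mbox{where}\qquad p(s):=q(s)^3=e^{3\tau(s)}.
\end{equation}
The function $p$ is bounded and bounded away from zero. The reflected function $\tilde\omega=\tilde\tau+i\tilde\theta$ also satisfies \eqref{eq:Bern}, with
\[
\tilde p(s)=p(-s),\qquad \tilde\theta(s)=-\theta(-s).
\]
Suppose that the surface point $\zeta=0$ lies on the line $x=0$. If $\omega=\tilde\omega$, then $z$ and $-\tilde z$ have the same derivative and the same value at $\zeta=0$. They are therefore equal, and the flow is symmetric about $x=0$.

In these variables the slope criterion reads
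\begin{equation}\label{eq:crit}
|p'|+1-\cos\theta_*\leq 2\pi p\qquad\mbox{on }\R.
\end{equation}

\subsection{The convolution kernel}
Let $L$ be the Fourier multiplier operator with symbol $m(k)=\tanh(k)/k$. It acts on bounded functions as convolution with
\[
K(x)=\frac1\pi\log\coth\frac{\pi|x|}{4}.
\]
We shall use that
\begin{equation}\label{eq:K}
-K'(x)=\frac1{2\sinh(\pi x/2)}\quad\mbox{for } x>0,\qquad\quad -\int_0^\infty xK'(x)\,dx=\int_0^\infty K(x)\,dx=\frac12 .
\end{equation}

\begin{lem}\label{lem:rep}
Let $f=\sigma+ih\in\A$, and let $\sigma'$ be bounded on $\R$. Then
\begin{equation}\label{eq:rep}
h(s)=L\sigma'(s)=\int_0^\infty\frac{\sigma(s+x)-\sigma(s-x)}{2\sinh(\pi x/2)}\,dx .
\end{equation}
\end{lem}

\begin{proof}
The bounded harmonic function $h$ vanishes on $t=-1$ and satisfies $h_t=\sigma'$ on $t=0$. One bounded solution of this mixed problem is obtained by applying the multiplier $\sinh(k(t+1))/(k\cosh k)$ to $\sigma'$. The difference of two bounded solutions, extended evenly across $t=0$, is a bounded harmonic function in $|t|<1$ with zero boundary values, and so it vanishes. This proves the first equality. The second follows from
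\[
L\sigma'(s)=\int_0^\infty K(x)\,\partial_x\big[\sigma(s+x)-\sigma(s-x)\big]\,dx
\]
by an integration by parts.
\end{proof}

In particular, $\theta=L(p^{-1}\sin\theta)$, which together with \eqref{eq:Bern} is Nekrasov's equation.

\subsection{The weighted identity}
Throughout the rest of the paper we set
\[
M(s):=\frac1{\sinh^2(\pi s)},\qquad\mbox{so that}\qquad -M'(s)=2\pi\coth(\pi s)M(s)\quad\mbox{for } s>0 .
\]

\begin{thm}[Weighted identity]\label{thm:id}
Let $f\in\A$ satisfy $\Ima f(0)=0$, and write $f-\tilde f=\sigma+ih$. Then all integrals below converge absolutely, and
\begin{align}
\int_0^\infty Mh^2\,ds&\leq\int_0^\infty M\sigma^2\,ds,\label{eq:re}\\
\int_0^\infty M\sigma h\,ds&=-2\int_{-1}^0\frac{(\Ima f(it))^2}{\sin^2(\pi t)}\,dt.\label{eq:im}
\end{align}
In particular, the left-hand side of \eqref{eq:im} is negative unless $f=\tilde f$.
\end{thm}

\begin{proof}
Set $F=f-\tilde f$. On the imaginary axis we have $F(it)=2i\Ima f(it)$. Hence $F(0)=0$ by assumption, and $F(-i)=0$ because $f$ is real on $t=-1$. The points $0$ and $-i$ are the only zeros of $\sinh(\pi\zeta)$ in $\overline S$, and they are simple. Since $F\in C^1(\overline S)$, the function
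\[
G(\zeta):=\frac{F(\zeta)}{\sinh(\pi\zeta)}
\]
is holomorphic in $S$ and extends continuously to $\overline S$. Since $F$ is bounded, $|G(s+it)|\leq Ce^{-\pi|s|}$. Moreover,
\[
G(s-i)=-\frac{F(s-i)}{\sinh(\pi s)}\qquad\mbox{and}\qquad G(it)=\frac{2\Ima f(it)}{\sin(\pi t)}
\]
are real. We apply Cauchy's theorem to $G^2$ on the rectangle $(0,X)\times(-1,0)$ and let $X\to\infty$. This gives
\[
\int_0^\infty M(\sigma+ih)^2\,ds=\int_0^\infty G(s-i)^2\,ds-i\int_{-1}^0G(it)^2\,dt .
\]
The real part of this equation yields \eqref{eq:re}, and the imaginary part is \eqref{eq:im}. If the integral in \eqref{eq:im} vanishes, then $F$ vanishes on a segment inside $S$, and hence identically.
\end{proof}

\begin{remark}
The decay rate of $M$ is dictated by the linearized problem. At a uniform stream with $q^3=p$, this problem has solutions $\theta=e^{\gamma s}\sin(\gamma(t+1))$ with $\gamma\cot\gamma=1/p$. One pair of roots $\pm\gamma$ corresponds to small periodic waves or to the tails of solitary waves. All other roots are real and satisfy $|\gamma|>\pi$, and the smallest of them tends to $\pi$ in modulus as $p\to0$. The weight $M$ makes use of this entire gap.
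\end{remark}

\section{Symmetry of traveling waves}\label{S:3}

\subsection{A priori bounds}
We first show that a bound on the height implies the slope criterion. The next lemma rests on the positivity of the pressure, and the argument is familiar from the theory of Stokes waves, cf. \cite{Con,Var}. We include it because our waves are neither periodic nor monotone.

\begin{lem}\label{lem:u}
Every steady wave satisfies $q(s)\cos\theta(s)\geq\inf_\R q$ for all $s\in\R$.
\end{lem}

\begin{proof}
The pressure $P=R-y-\frac12e^{2\tau}$ is bounded and superharmonic in $S$, and it vanishes on $t=0$. Since $y_t=e^{-\tau}\cos\theta$ and $\tau_t=-\theta_s$, we have
\begin{equation}\label{eq:Pt}
P_t=-e^{-\tau}\cos\theta+e^{2\tau}\theta_s .
\end{equation}
In particular, $P_t<0$ on $t=-1$. For $\delta>0$, the superharmonic function $P+\delta\cosh(s)\cos(t+1)$ tends to infinity as $|s|\to\infty$, so it attains its minimum on $\partial S$. Its $t$-derivative is negative on $t=-1$. The minimum is therefore attained on $t=0$, where the function is positive. Letting $\delta\to0$, we find $P\geq0$ in $S$. Consequently $P_t\leq0$ on $t=0$, which by \eqref{eq:Pt} means $p\theta'\leq\cos\theta$. Using \eqref{eq:Bern} we compute
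\[
(q\cos\theta)'=q^{-2}(\cos\theta-p\theta')\sin\theta .
\]
Thus $q\cos\theta$ is nondecreasing where $\theta>0$ and nonincreasing where $\theta<0$.

If $\theta(s_0)=0$, the claim at $s_0$ is clear. Let $\theta(s_0)>0$, and let $(s_1,s_0]$ be the largest interval with right endpoint $s_0$ on which $\theta>0$. There is a sequence $s^{(n)}\downarrow s_1$ with $\theta(s^{(n)})\to0$. This follows from continuity if $s_1$ is finite, and from \eqref{eq:Bern} and the boundedness of $p$ if $s_1=-\infty$. Hence
\[
q(s_0)\cos\theta(s_0)\geq\liminf_{n\to\infty}q(s^{(n)})\cos\theta(s^{(n)})\geq\inf_\R q .
\]
The case $\theta(s_0)<0$ follows by reflection.
\end{proof}

\begin{satz}\label{prop:height}
A steady wave with $p\geq\frac15$ on $\R$ satisfies the slope criterion.
\end{satz}

\begin{proof}
Lemma \ref{lem:u} gives
\begin{equation}\label{eq:pcos}
p\geq\frac1{5\cos^3\theta}.
\end{equation}
We use this to bound $\theta_*$. First,
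\[
|\tau'|=\frac{|\sin\theta|}{p}\leq5|\sin\theta|\cos^3\theta\leq\frac{15\sqrt3}{16}<\frac{13}8 .
\]
Second, $|p'|\leq3$ and $p\geq\frac15$, so the ratio of the values $p(s\pm x)$ is at most $1+30x$ for $x>0$. Therefore
\[
|\tau(s+x)-\tau(s-x)|\leq\min\Big\{\frac{13}4x,\ \frac13\log(1+30x)\Big\}.
\]
The concave function $\frac13\log(1+30x)$ lies below its tangent at $x=\frac23$, and hence below $0.7+0.48x$. We insert the first bound in \eqref{eq:rep} for $x\leq\frac15$ and the second for $x\geq\frac15$. With \eqref{eq:K}, the inequality $2\sinh(\pi x/2)\geq\pi x$ and $K(\frac15)<0.6$, we obtain
\[
\theta_*\leq\frac{13}{20\pi}+0.7\,K\big(\tfrac15\big)+\frac{0.48}2<0.21+0.42+0.24=0.87 .
\]
It follows that $1-\cos\theta_*\leq\frac12\theta_*^2<\frac25$.

By \eqref{eq:pcos} it remains to check, with $X=|\sin\theta|$, that
\[
(1-X^2)^{3/2}\Big(3X+\frac25\Big)\leq\frac{2\pi}5\qquad\mbox{for}\quad 0\leq X\leq1 .
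\]
The left-hand side is largest at the positive root of $4X^2+\frac25X-1=0$, which lies in $(0.452,0.453)$. Its maximum is thus at most $(1-0.452^2)^{3/2}\cdot1.759<1.25<2\pi/5$.
\end{proof}

\subsection{Symmetry of steady water waves}
We now combine Theorem \ref{thm:id} with Bernoulli's law. The hypothesis of the next lemma is weaker than \eqref{eq:crit}, because $\coth(\pi s)>1$.

\begin{lem}[Tangency lemma]\label{lem:tangency}
Consider a steady wave with $\theta(0)=0$. Suppose that
\begin{equation}\label{eq:weak}
2\pi\coth(\pi s)\,\rho(s)+\rho'(s)\geq1-\cos\theta_*\qquad\mbox{for all } s>0
\end{equation}
holds both for $\rho=p$ and for $\rho=\tilde p$. Then $\omega=\tilde\omega$.
\end{lem}

\begin{proof}
Write $\omega-\tilde\omega=\sigma+ih$, and set
\[
w:=p-\tilde p,\qquad \e:=\frac{1-\cos\theta_*}2 .
\]
For $\mu\in[0,1]$, let $p_\mu=\mu p+(1-\mu)\tilde p$ and $\theta_\mu=\mu\theta+(1-\mu)\tilde\theta$. On the line $t=0$ we have $3\sigma=\log p-\log\tilde p$, and \eqref{eq:Bern} gives $w'=3(\sin\theta-\sin\tilde\theta)$. Hence
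\begin{equation}\label{eq:diff}
3\sigma=\kappa w,\qquad w'=3\chi h,\qquad\mbox{where}\qquad \kappa:=\int_0^1\frac{d\mu}{p_\mu},\qquad \chi:=\int_0^1\cos\theta_\mu\,d\mu .
\end{equation}
We estimate
\[
I:=\int_0^\infty M\chi\sigma h\,ds
\]
from above and from below. The integral converges absolutely by Theorem \ref{thm:id}, applied to $f=\omega$.

\smallskip
\emph{Upper bound.} Since $\cos\theta_*\leq\chi\leq1$, we have $|\chi-(1-\e)|\leq\e$. The Cauchy--Schwarz inequality and \eqref{eq:re} yield
\begin{equation}\label{eq:upper}
I\leq(1-\e)\int_0^\infty M\sigma h\,ds+\e\int_0^\infty M\sigma^2\,ds .
\end{equation}

\smallskip
\emph{Lower bound.} By \eqref{eq:diff} we have $\chi\sigma h=\frac1{18}\kappa(w^2)'$. Moreover, $w(0)=0$ and $w'(0)=6\sin\theta(0)=0$. Thus $w(s)=o(s)$ as $s\to0$, and $M\kappa w^2$ tends to zero both at the origin and at infinity. An integration by parts gives
\begin{equation}\label{eq:parts}
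I=-\frac1{18}\lim_{\delta\downarrow0}\int_\delta^\infty(M\kappa)'w^2\,ds .
\end{equation}
Condition \eqref{eq:weak} is preserved under convex combinations, so it holds for every $p_\mu$. Together with Jensen's inequality, this shows that
\begin{equation}\label{eq:weight}
-(M\kappa)'=M\int_0^1\frac{2\pi\coth(\pi s)\,p_\mu+p_\mu'}{p_\mu^2}\,d\mu\geq2\e M\int_0^1\frac{d\mu}{p_\mu^2}\geq2\e M\kappa^2 .
\end{equation}
Since $\kappa^2w^2=9\sigma^2$, we arrive at
\begin{equation}\label{eq:lower}
I\geq\e\int_0^\infty M\sigma^2\,ds .
\end{equation}

\smallskip
Because $\e<1$, the estimates \eqref{eq:upper} and \eqref{eq:lower} imply $\int_0^\infty M\sigma h\,ds\geq0$. By Theorem \ref{thm:id}, this is possible only if $\omega=\tilde\omega$.
\end{proof}

\begin{remark}
The proof also gives information on waves that violate the slope criterion. Suppose that $\theta(0)=0$ and that \eqref{eq:weak} holds only for $0<s\leq\ell$, where $\ell\geq1$. Then \eqref{eq:weight} holds on $(0,\ell]$, while both of its sides are $O(e^{-2\pi s})$ for $s>\ell$. Hence \eqref{eq:lower} holds up to an error $O(e^{-2\pi\ell})$, and \eqref{eq:im} and \eqref{eq:upper} give
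\[
\int_{-1}^0\theta(it)^2\,dt\leq Ce^{-2\pi\ell},
\]
where $C$ depends only on $\inf p$ and $\sup p$. Thus the flow below a crest or trough is horizontal, up to an error that is exponentially small in the distance to the nearest point where the slope criterion fails.
\end{remark}

The tangency lemma needs a critical point. Its existence amounts to the classical fact that there are no monotone fronts, cf. \cite{BL}.

\begin{lem}\label{lem:front}
The profile of every steady wave has a critical point.
\end{lem}

\begin{proof}
We use the two identities
\begin{equation}\label{eq:cons}
\int_{-1}^0\Rea e^{-\omega(s+it)}\,dt+\frac{q(s)^2}2=R,\qquad\quad \int_{-1}^0\Rea e^{\omega(s+it)}\,dt-\frac{q(s)^4}4=\mathrm{const}.
\end{equation}
The first is Bernoulli's law, since $y_t=\Rea e^{-\omega}$. The second expresses the conservation of flow force. By the Cauchy--Riemann equations, the $s$-derivative of the second integral is $q\sin\theta$, and this equals $(q^4/4)'$ by \eqref{eq:Bern}.

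Suppose that $\theta(s)\neq0$ for all $s\in\R$. Then $q$ is strictly monotone, and it has distinct positive limits $q_\pm$ as $s\to\pm\infty$. Dominated convergence in \eqref{eq:rep} shows that $\theta(s)\to0$. Extend $\omega$ by Schwarz reflection to the strip $-2<t<0$. The Poisson formula in this strip then gives $\omega(s+it)\to\log q_\pm$ for every $t$. Passing to the limit in \eqref{eq:cons}, we find
\[
\frac1{q_+}+\frac{q_+^2}2=\frac1{q_-}+\frac{q_-^2}2,\qquad\quad q_+-\frac{q_+^4}4=q_--\frac{q_-^4}4 .
\]
After division by $q_+-q_-$, these equations become
\[
q_+q_-(q_++q_-)=2,\qquad\quad (q_+^2+q_-^2)(q_++q_-)=4 .
\]
They imply $q_+^2+q_-^2=2q_+q_-$, that is $q_+=q_-$, which is a contradiction.
\end{proof}

\begin{thm}[Classification of steady waves]\label{thm:class}
A steady wave that satisfies the slope criterion is symmetric about every critical point of $\eta$. It is a uniform stream, a Stokes wave or a solitary wave.
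\end{thm}

\begin{proof}
Let $\eta'(x_0)=0$. After translations in $x$ and $s$, we may assume that $x_0=0$ and that this surface point corresponds to $\zeta=0$. Then $\theta(0)=0$, and \eqref{eq:crit} implies \eqref{eq:weak} for $p$ and $\tilde p$. Lemma \ref{lem:tangency} gives $\omega=\tilde\omega$, so the flow is symmetric about $x_0$.

By Lemma \ref{lem:front}, there is at least one critical point. If there is exactly one, then $\eta$ is even about it, bounded, and strictly monotone on either side. The wave is therefore solitary.

Suppose now that there are at least two critical points. For any two of them, $x_1<x_2$, the composition of the two reflections shows that the flow has period $2(x_2-x_1)$. If $\eta$ is constant, then $\theta=0$ on $\partial S$. In that case $\omega$ is constant and the flow is a uniform stream. Otherwise $\eta$ has a minimal period $\lambda>0$, and the distance between any two critical points is a multiple of $\lambda/2$. Thus $\eta$ has at most two critical points per minimal period. These are its maximum and its minimum. They are at distance $\lambda/2$, so the flow has period $\lambda$, and it is a Stokes wave.
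\end{proof}

Proposition \ref{prop:height} and Theorem \ref{thm:class} together prove the Main Theorem.

\subsection{Symmetry for a nonlocal dispersive equation}
We finally return to \eqref{eq:model}, with
\[
m(k)=\frac{\tanh k}{k}=\sum_{n=0}^\infty\frac{2}{k^2+(n+\frac12)^2\pi^2}.
\]
This symbol has order $-1$, and $m(\sqrt{\,\cdot\,})$ is completely monotone, so it belongs to the class considered in \cite{BP}. A traveling wave $\mathsf u=\phi(x-ct)$ satisfies
\begin{equation}\label{eq:steady}
-c\phi+L\phi+\phi^2=B
\end{equation}
for some constant $B$. Here too a pointwise bound on the slope can take the place of both periodicity and the reflection criterion.

\begin{thm}\label{thm:model}
Let $\phi\in C^2(\R)$ be a solution of \eqref{eq:steady} with $\phi$, $\phi'$ and $\phi''$ bounded. Suppose that $\sup\phi<\frac c2$ and
\[
|\phi'|\leq\pi(c-2\phi)\qquad\mbox{on }\R .
\]
Then $\phi$ is even about each of its critical points. In particular, if $\phi$ is periodic and not constant, then it is symmetric and has exactly one crest per minimal period.
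\end{thm}

\begin{proof}
Let $H$ be the bounded harmonic function in $S$ with $H=0$ on $t=-1$ and $H_t=\phi'$ on $t=0$. By Schauder estimates, its gradient is bounded and continuous up to the boundary. Hence $H$ is the imaginary part of a function $f\in\A$ with $\Rea f=\phi$ on $t=0$. Lemma \ref{lem:rep} and \eqref{eq:steady} show that
\[
\Ima f=L\phi'=(c-2\phi)\phi'\qquad\mbox{on } t=0 .
\]
After a translation, let $\phi'(0)=0$, so that Theorem \ref{thm:id} applies to $f$. Set $\tilde\phi(s)=\phi(-s)$ and $b=c-\phi-\tilde\phi$. Then $b$ is bounded away from zero, and $|b'|\leq2\pi b$ by assumption. The trace of $f-\tilde f=\sigma+ih$ on $t=0$ is given by
\[
\sigma=\phi-\tilde\phi,\qquad h=(b\sigma)' .
\]
Since $\sigma(s)=o(s)$ as $s\to0$, we may integrate by parts as in \eqref{eq:parts} and obtain
\[
\int_0^\infty M\sigma h\,ds=\frac12\int_0^\infty\frac Mb\big((b\sigma)^2\big)'\,ds=\frac12\int_0^\infty M\big(2\pi\coth(\pi s)\,b+b'\big)\sigma^2\,ds\geq0 .
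\]
Theorem \ref{thm:id} gives $f=\tilde f$, and hence $\phi=\tilde\phi$. The statement on periodic solutions follows as in the proof of Theorem \ref{thm:class}.
\end{proof}

\end{document}
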